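# Langlands duality for logarithmic Higgs bundles over the whole Hitchin base

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an almost simple complex group. We consider semistable $G$-Higgs bundles on a curve of genus at least 3, with simple poles along a nonempty divisor of even degree. We show that the Poincaré bundle relating the smooth Hitchin fibres for $G$ and ${}^LG$ extends to a maximal Cohen–Macaulay sheaf on the whole fibre product of the two moduli stacks. This sheaf induces an equivalence of quasi-BPS categories, exchanging degrees and weights. This proves the logarithmic form of a conjecture of Pădurariu and Toda in every Lie type, with no coprimality hypothesis. In particular, the self-dual quotients arising from theories of class $\mathcal S$ remain self-dual across the discriminant.

## 1. Introduction

Hitchin systems arise as the Coulomb branches of theories of class $\mathcal S$ on a circle, and S-duality predicts that the systems for Langlands dual groups are mirror to each other. Where the cameral curve is smooth this is a theorem [HT, DP, CZ]. Derryberry [De] extended it to finite $B$-fields and to quotients by subgroups $\Gamma\subset H^1(C;Z(G))$, and found self-dual quotients. His derived equivalence is confined to the complement of the discriminant, and he leaves its extension open. He also identifies an obstacle outside type A: every component of the moduli space has strictly semistable points.

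At such points the moduli space is singular and the derived category of the stack is too large. Pădurariu and Toda replace it by the *quasi-BPS category* $\mathbb T_G(\chi)_w$ of degree $\chi$ and central weight $w$, which is locally a noncommutative resolution in the sense of [ŠV]. They conjecture that Langlands duality exchanges these categories. The conjecture is stated in [PT1] for twisted Higgs bundles in type A, and in [PT2] for the canonical twist and arbitrary $G$.

Let $C$ be a smooth projective complex curve of genus $g\ge3$, and let $D$ be a nonempty reduced divisor of even degree. Let $\mathcal X$ and $\mathcal Y$ be the stacks of semistable $K_C(D)$-valued Higgs bundles for $G$ and ${}^LG$, over their common Hitchin base $B$.

**Theorem A.** *Let $G$ be any almost simple group.*

1. *The Poincaré line bundle extends to a maximal Cohen–Macaulay sheaf $P$ on $\mathcal X\times_B\mathcal Y$, flat over both factors.*
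2. *For all $\chi\in\pi_1(G)$ and $w\in\pi_1({}^LG)$, the integral transform with kernel $P$ is a $B$-linear equivalence*
$$\mathbb T_{{}^LG}(w)_{-\chi}\xrightarrow{\ \sim\ }\mathbb T_G(\chi)_w .$$

The closest earlier equivalences are in type A. Arinkin [Ar] and Melo–Rapagnetta–Viviani [MRV] treat integral and reduced spectral curves. In rank two, Li [Li] constructs $P$, and [PT1] deduces an equivalence over the whole base in the coprime case and in genus zero. Toda [To1, To2] works over open sets larger than the elliptic locus, and a result for twisted $GL_2$-Higgs bundles over the whole base is announced in [To3]. A partial transform for general integrable systems is constructed in [AF].

We do not settle the case $D=\emptyset$, which is the setting of [De]. For it we obtain only the two-periodic statement of Example 4.3. Nor do we treat the larger limit categories of [PT2].

### 1.1 Summary of mathematical results

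Section 2 reviews the Hitchin fibration and defines $P$ as a reflexive sheaf.

Section 3 proves Theorem A. Sections 3.1–3.3 show that everything follows from flatness of $P$. The method is the comparison of depth with codimension used in [Ar]. At strictly semistable points this comparison falls short by one degree. We recover that degree by showing that the extreme weights of $P$ on one factor occur only at strictly semistable points of the other.

Section 3.4 proves flatness. After one convolution, the transform of an ample bundle has rank $p^n$ for a prime $p$. Modulo $p$ we identify it with a splitting module for crystalline differential operators.

Section 4 gives examples. Appendix A contains dimension estimates, Appendix B treats bundles on degenerate fibres, and Appendix C carries out the quantisation. Obtaining vector bundles by quantising modulo $p$ is an idea of [BMR, BFG, Ka]. The relation between differential operators modulo $p$ and smooth Hitchin fibres is due to [BB, CZ, Tr].

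### 1.2 Notation and conventions

Put $L=K_C(D)$ and $\ell=\deg L$, and fix a square root of $L$. The group $G$ has rank $r$, centre $Z$, maximal torus $T$, Weyl group $W$ and maximal nilpotent subalgebra $\mathfrak n$. Points need not be closed. Depth and codimension on a stack are computed on a smooth chart. We write MCM for maximal Cohen–Macaulay, and $t_\sigma$ for translation by $\sigma$.

## 2. Review of Higgs bundles and the Poincaré sheaf

### 2.1 The Hitchin fibration

Let $\tilde C\to C\times B$ be the universal cameral curve. Its total space is smooth. We use the following facts and their counterparts for $\mathcal Y$.

**(H1)** [CFFM, Theorems B, C]. The stack $\mathcal X$ is smooth, with components $\mathcal X^\chi$ for $\chi\in\pi_1(G)$. It has a good moduli space $\pi:\mathcal X\to X$, projective over $B$. Both $\mathcal X$ and $X$ are flat over $B$, of relative dimension $n=\ell\dim\mathfrak n+(g-1)r$. By the same results for Levi subgroups, the strictly semistable locus has dimension $<n$ in each fibre of $X$. The canonical bundle of $\mathcal X$ is trivial, because $\det\mathfrak g$ is.

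**(H2)** [Ng, §4], [CFFM, Theorem D]. The Picard stack $\mathcal P$ of torsors under the regular centraliser acts on Higgs bundles, and the Hitchin section identifies it with the regular locus. There are homomorphisms $\iota:\mathcal P\to \mathrm{Bun}_T(\tilde C/B)$ and $\mathrm{Nm}$ in the opposite direction, with $\mathrm{Nm}\circ\iota=|W|$. The fibrewise identity component $\mathcal P^\circ$ preserves $\mathcal X$ and consists of stable Higgs bundles. It is a $Z$-gerbe over a smooth group scheme $A$, which acts on $X$ with affine stabilisers.

**(H3)** [Ng, §§4.10, 4.16]. If $\tilde C_b$ is reduced, then $\mathcal X_b$ is reduced and its regular locus is dense. Call such a $b$ *elliptic* if it does not come from the Hitchin base of a proper Levi subgroup. In that case every Higgs bundle over $b$ is stable and $\pi_0(\mathcal P_b)$ is finite.

**(H4)** [BP]. Semistable $L$-valued Higgs vector bundles of degree zero form a Tannakian category. It contains the bundles associated with any point of $\mathcal X$. In particular, an automorphism of a point of $\mathcal X$ is determined by its value at one point of $C$.

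Let $\delta(b)$ be the dimension of the affine part of $A_b$, and put $\epsilon(b)=\operatorname{codim}b-\delta(b)$. The next lemma is proved in Appendix A.

**Lemma 2.1.**

(a) *Always $\epsilon(b)\ge0$. If $b$ is not elliptic then $\epsilon(b)\ge1$. If $\tilde C_b$ is not reduced then $\epsilon(b)\ge2$.*

(b) *If $x\in\mathcal X_b$ has $\dim\operatorname{Aut}(x)>0$, then $\operatorname{codim}_{\mathcal X_b}x\ge\dim\operatorname{Aut}(x)+2$.*

(c) *Outside a subset of codimension two in $\mathcal X$, the underlying $G$-bundle is stable.*

(d) *There is a conical open set $B^1$ of elliptic points, with complement of codimension $\ge2$, over which the following hold: $A$ is semiabelian with $\delta\le1$; the map $\pi$ is a $Z$-gerbe; each $X^\chi$ has geometrically integral fibres; and all residues along $D$ are regular.*

We will shrink $B^1$ finitely often, keeping these properties. By (c) and [BH], the group $\operatorname{Pic}\mathcal X^\chi=\operatorname{Pic}\mathrm{Bun}_G^\chi$ has rank one, and its torsion is killed by $|\pi_1(G)|$.

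### 2.2 The Poincaré sheaf

Over the complement $B^0$ of the discriminant, $\mathcal P$ and ${}^L\mathcal P$ are shifted Cartier dual ([DP]; for general $L$, [CZ, Theorem 1.2.1]). The Poincaré line bundle satisfies
$$P_{\mathrm{Nm}E,\,y}\cong\langle E,\iota y\rangle ,\tag{2.1}$$
where the right side is the Deligne pairing on $\tilde C$. Thus $P^{\otimes|W|}\cong\langle\iota x,\iota y\rangle$ is symmetric in the two groups. On $\mathcal X^\chi\times_B\mathcal Y^w$ the two centres act on $P$ with weights $w$ and $\chi$.

The stack $\mathcal X\times_B\mathcal Y$ is a normal local complete intersection. Extend $P$ to a reflexive sheaf on it, and write $P^{-1}$ for the reflexive dual. By Lemma 2.1(d), on each component every divisor lying over the discriminant is pulled back from $B$, hence is principal. So the extension is unique up to isomorphism.

In the same way $P$ extends to line bundles on the smooth stacks $\mathcal P\times_B\mathcal Y$ and $\mathcal X\times_B{}^L\mathcal P$, and identities known over $B^0$ extend over $B$. In particular,
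$$P_{\sigma x,y}\cong P_{x,y}\otimes P_{\sigma,y},\qquad P_{x,\tau y}\cong P_{x,y}\otimes P_{x,\tau}\tag{2.2}$$
in families, wherever both sides are defined. We abbreviate $P_{\sigma,-}$ and $P_{-,\tau}$ to $P_\sigma$ and $P_\tau$. For $\sigma\in\mathcal P^\circ$, stabilisers act trivially on $P_\sigma$ by connectedness, so it descends to $Y$.

For an unramified point $\tilde c\in\tilde C_b$ and $\lambda\in X_*(T)$, put $a_\lambda(\tilde c)=\mathrm{Nm}\,\mathcal O(\lambda\tilde c)$. By (2.1), $P_{a_\lambda(\tilde c)}$ is the line bundle attached by $\lambda$ to the ${}^LT$-reduction that the Higgs field defines at $\tilde c$.

Integral invariant forms, composed with $\iota$ and $\mathrm{Nm}$, give isogenies $\phi:\mathcal P^\circ\to{}^L\mathcal P^\circ$ and $\psi:{}^L\mathcal P^\circ\to\mathcal P^\circ$. They are symmetric over $B^0$, and the Picard groups have rank one. After rescaling, there are therefore ample line bundles $\theta$ on $X$ and $\theta_Y$ on $Y$ with
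$$t_\sigma^*\theta\cong\theta\otimes P_{\phi\sigma},\qquad t_\tau^*\theta_Y\cong\theta_Y\otimes P_{\psi\tau},\qquad\psi\phi=m\in\mathbb Z_{>0}.\tag{2.3}$$
In families these hold up to line bundles on the parameter space.

For $y\in Y_b$, let $u(y)$ be the codimension in $Y_b$ of the closure of ${}^LA_b\cdot\overline{\{y\}}$.

**Lemma 2.2.** *Let $K$ be a bounded coherent complex on $Y\times_BY$, or on an étale chart of it. Suppose that its pullback to $\mathcal P^\circ\times_BY\times_BY$ is unchanged by tensoring with $P_{\sigma,y_1}^{-1}\otimes P_{\sigma,y_2}$. Then a point $z$ of its support lying over $(y_1,y_2)$ and $b$ satisfies*
$$\operatorname{codim}z\ge n+\epsilon(b)+u(y_1)+u(y_2).$$
*Similarly, over the elliptic locus, a complex on $\mathcal Y$ unchanged by tensoring with $P_{\sigma,y}$ is supported at points with $\operatorname{codim}y\ge n+\epsilon(b)+u(y)$.*

*Proof.* Work on a geometric fibre. Let $e(y)\in\operatorname{Pic}(\mathcal P_b^\circ)_{\mathbb Q}$ be the class of $P_{-,y}$. Taking the determinant of a fibre of a cohomology sheaf of $K$ gives $e(y_1)=e(y_2)$ on the support.

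We have $e(\tau y)=e(y)+e(\tau)$ and $e(\phi\sigma)=t_\sigma^*\theta-\theta$. The ample bundle $\theta|_{A_b}$ comes from an ample bundle on the abelian quotient of $A_b$, and pullback from that quotient has finitely generated kernel on Picard groups. So $\{\tau:e(\tau)=0\}$ is a countable union of cosets of the affine part.

Hence the map $(\tau,y_1,y_2)\mapsto(y_1,\tau y_2)$, restricted to ${}^LA_b\times\overline{\{z\}}$, has fibres of dimension at most $\delta(b)$. This gives the inequality. The second assertion is proved in the same way. ∎

### 2.3 Quasi-BPS categories

For a cocharacter $\nu:\mathbb G_m\to\operatorname{Aut}(x)$, let $\eta_\nu$ be $\ell$ times the sum of the positive weights of $\nu$ on $\mathfrak g$. By Riemann–Roch and (H4), the tangent complex at $x$ has class $\ell[\mathfrak g]$. So $\eta_\nu$ is also the sum of the positive weights on the tangent complex.

**Definition 2.3** ([PT2, BPT]). The category $\mathbb T(\mathcal X)\subset D^b(\mathcal X)$ consists of the complexes whose derived fibre at each $x$ has $\nu$-weights in $[-\eta_\nu/2,\eta_\nu/2]$, for every $\nu$. Its summand on $\mathcal X^\chi$ of $Z$-weight $w$ is $\mathbb T_G(\chi)_w$.

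Étale locally on $X$, each object of $\mathbb T(\mathcal X)$ is a bounded complex of vector bundles lying in $\mathbb T(\mathcal X)$. Indeed, one may take a minimal equivariant resolution on a Luna slice.

We also use Van den Bergh's criterion [ŠV, §4.4]. Let a reductive group $H$ act on a self-dual representation $V$ that has a stable point. Let $U$ be a representation of $H$. Suppose that for each $\nu\ne0$, every $\nu$-weight of $U$ has absolute value less than the sum of the positive $\nu$-weights of $V-\operatorname{Lie}H$. Then $(U\otimes\mathbb C[V])^H$ is Cohen–Macaulay.

## 3. Duality over the whole Hitchin base

Let $\Phi:D^b(\mathcal Y)\to D^b(\mathcal X)$ and $\Phi^t:D^b(\mathcal X)\to D^b(\mathcal Y)$ be the two transforms with kernel $P$. In Sections 3.1–3.3 we work over an open subset of $B$ on which the following condition holds.

**(F)** *Both $P$ and $P^{-1}$ are flat over $\mathcal X$ and over $\mathcal Y$.*

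### 3.1 The Cohen–Macaulay property

**Lemma 3.1.** *Assume* (F). *Over the elliptic locus, the derived direct images of $P^{\pm1}$ on either factor are supported on the Hitchin section.*

*Proof.* Consider the direct image of $P$ from $\mathcal X^\chi\times_B\mathcal Y$ to $\mathcal Y$. It has Tor amplitude $[0,n]$, and its support has codimension $\ge n$ by Lemma 2.2. So it is a Cohen–Macaulay sheaf in degree $n$, of pure codimension $n$. By the same lemma, the generic points of its support are regular Higgs bundles.

For $\tau\in{}^L\mathcal P_b$, the line bundle $P_\tau$ is numerically trivial on the reduced connected stack $\mathcal X^\chi_b$. By Serre duality, $\tau$ lies in the support exactly when $P_\tau$ is trivial. These $\tau$ form a subgroup $\Sigma_b$, which is zero over $B^0$.

Suppose that the support has a component other than the Hitchin section. Passing to identity components of the groups $\Sigma_b$, we find such a component that meets the section. By Hartshorne's connectedness theorem, one of them meets the section in a divisor.

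Over the generic point of that divisor, $\Sigma_b$ has positive dimension. By the proof of Lemma 2.2 it contains the torus of ${}^LA_b$. The element $-1$ of this torus lifts to a nonzero 2-torsion section $\tau$ over the strict henselisation. The torsion bundle $P_\tau$ is trivial on the special fibre, hence trivial by proper base change. This contradicts duality on the generic fibre. The other cases are identical. ∎

**Proposition 3.2.** *Assume* (F). *Then $P$ is MCM.*

*Proof.* Let $\mathcal Z$ be the locus where $P$, equivalently $P^{-1}$, is not MCM. It is stable under $\mathcal P^\circ\times_B{}^L\mathcal P^\circ$, and neither coordinate of a point of $\mathcal Z$ is regular. Let $\xi$ be a generic point of $\mathcal Z$, of codimension $d$, lying over $x$, $y$ and $b$.

On the punctured spectrum at $\xi$ the sheaf $P$ is MCM. So local duality pairs $H^i_\xi(P)$ perfectly with $H_\xi^{d+1-i}(P^{-1})$ for $2\le i\le d-1$. Together with (F), this gives
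$$\operatorname{codim}x+\operatorname{codim}y\le\operatorname{depth}_\xi P+\operatorname{depth}_\xi P^{-1}\le d+1 .$$
Put $a=\dim\operatorname{Aut}(y)$. The fibre $\mathcal Z_x$ contains the orbit of $y$, which has dimension at least $n-\delta(b)-a$. Hence $d\le\operatorname{codim}x+\delta(b)+a$, and so
$$\epsilon(b)+\operatorname{codim}_{\mathcal Y_b}y-a\le1 .$$
Lemma 2.1(b) now gives $a=0$, and Lemma 2.1(a) shows that $\tilde C_b$ is reduced. Since $y$ is not regular, $\operatorname{codim}_{\mathcal Y_b}y\ge1$. So $\epsilon(b)=0$, the point $b$ is elliptic, and all the inequalities are equalities.

Choose $x$ to be a geometric generic point of the image of $\mathcal Z$. By the above, $\mathcal Z_x$ is a finite union of closed orbits of dimension $n-\delta(b)$. Let $\mathcal N$ be the cone of $P^{-1}\to R\mathcal Hom(P,\mathcal O)$; its support is $\mathcal Z$. By Lemma 3.1 and Serre duality, its direct image on $\mathcal X$ vanishes at nonregular elliptic points. By (2.2), its derived fibre therefore satisfies
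$$R\Gamma(\mathcal Y_b,\mathcal N_x\otimes P_\sigma)=0\quad\text{for all }\sigma\in\mathcal P_b .\tag{3.1}$$

Automorphism groups in $\mathcal Y_b$ embed in ${}^LT$, so the bundles $P_{a_\lambda(\tilde c)}$ realise all their characters. After twisting by one of them, $\mathcal G=\pi_*\mathcal N_x$ is nonzero. Let $\mathcal H^q$ be its top cohomology sheaf, and let $O$ be an orbit in the support of $\mathcal H^q$.

The orbit $O$ is a torsor under an abelian variety. The sheaf $\mathcal H^q|_O$ is translation invariant, so it has a quotient in $\operatorname{Pic}^0(O)$. By (2.3), some $P_\sigma$ with $\sigma\in\mathcal P_b^\circ$ is inverse to this quotient. Then $H^{q+\dim O}(\mathcal G\otimes P_\sigma)$ surjects onto $H^{\dim O}(O,\mathcal O)\neq0$. This contradicts (3.1). ∎

### 3.2 Weights of the Poincaré sheaf

**Proposition 3.3.** *Assume* (F), *and let $\nu$ be a nontrivial cocharacter of $\operatorname{Aut}(y)$. The weights of $\nu$ on $P_{-,y}$ lie in $[-\eta_\nu/2,\eta_\nu/2]$. The summands of weight $\pm\eta_\nu/2$ are supported on the strictly semistable locus. The same holds with $\mathcal X$ and $\mathcal Y$ exchanged.*

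*Proof.* The pair $(y,\nu)$ is a Higgs bundle for a Levi subgroup ${}^LM$. Such pairs form a smooth stack $\mathcal Y_\nu$, flat over the Hitchin base $B_M$. The weight summands of $P$ on $\mathcal X\times_B\mathcal Y_\nu$ are flat over $\mathcal Y_\nu$ with MCM fibres. So it suffices to take $b$ generic in $B_M$, and to examine the generic points of $\mathcal X_b$. Here $\tilde C_b$ is reduced, so these are regular points $\sigma\in\mathcal P_b$.

View $\nu$ as a character of the dual Levi subgroup $M$, dominant for a parabolic $Q$ with Levi factor $M$. Every Higgs bundle over $b$ has a canonical generic $M$-reduction, hence an invariant $Q$-reduction. Let $\deg_\nu$ be the degree of the line bundle that $\nu$ attaches to this reduction.

A Borel subalgebra that contains a point of the Kostant slice is opposite to the Borel subalgebra defining the slice. So on the Hitchin section we have $\deg_\nu=-\ell\langle\nu,\rho^\vee\rangle=-\eta_\nu/2$.

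Both $\deg_\nu(\sigma)+\eta_\nu/2$ and the weight of $\nu$ on $P_{\sigma,y}$ are additive in $\sigma$. Up to one overall sign, both equal $\langle\nu,\lambda\rangle$ on $a_\lambda(\tilde c)$, for $\tilde c$ on the cameral curve of $M$. These elements generate a subgroup containing $|W|\mathcal P_b$. So the two functions agree up to sign.

Semistability says that $\deg_\nu\le0$, and equality excludes stability. The opposite parabolic gives the other bound. Weights can be computed on $P^{\otimes|W|}$, so the argument is symmetric. ∎

By base change, $\Phi$ takes values in $\mathbb T(\mathcal X)$ and $\Phi^t$ takes values in $\mathbb T(\mathcal Y)$.

### 3.3 Equivalence of categories

**Theorem 3.4.** *Assume* (F). *Then $\Phi:\mathbb T(\mathcal Y)\to\mathbb T(\mathcal X)$ is an equivalence.*

*Proof.* The functor $H\mapsto\Phi^t(H^\vee)^\vee$ is left adjoint to $\Phi$. By symmetry it is therefore enough to prove that $\Phi$ is fully faithful.

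For $F_1,F_2\in\mathbb T(\mathcal Y)$, put $Q_i=\pi_*(P\otimes F_i)$ on $\mathcal X\times_BY$. Using the projections from $Y\times_B\mathcal X\times_BY$, put
$$K=Rp_{13*}R\mathcal Hom(p_{12}^*Q_1,p_{23}^!Q_2).$$
Then $R\Gamma(K)=R\operatorname{Hom}(\Phi F_1,\Phi F_2)$. The action of $\Phi$ on morphisms is induced by the natural map
$$\Delta_*\pi_*R\mathcal Hom(F_1,F_2)\to K.$$
We must show that the cone $\mathcal C$ of this map vanishes. The question is étale local on $Y\times_BY$, so we may assume that $F_1$ and $F_2$ are vector bundles. Then the $Q_i$ are sheaves, flat over $\mathcal X$.

Let $f(y)=\dim\pi^{-1}(y)$. Since $\dim\mathcal Y_b=\dim Y_b$, we have $f(y)\le u(y)$. The functor $\pi_*$ is exact and commutes with local cohomology. So the direct image of an MCM sheaf has, at points over $y$, depth at least the codimension minus $f(y)$.

Suppose that $z$ is a generic point of the support of $\mathcal C$. Let it have codimension $\gamma$ and lie over $y_1,y_2,b$. Write $f_i=f(y_i)$. Lemma 2.2 gives
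$$\gamma\ge n+\epsilon(b)+f_1+f_2.\tag{3.2}$$

*Lower bound.* The space $Y$ is Cohen–Macaulay, and $p_{23}^!Q_2=\omega_{Y/B}\boxtimes Q_2[n]$. The depth estimate puts $R\Gamma_zK$ in degrees $\ge\gamma-n-f_2$. The same bound holds for the sheaf on the diagonal. Since $\mathcal C_z=R\Gamma_z\mathcal C$, we get
$$\mathcal C_z\in D^{\ge\gamma-n-f_2}\ \text{ off the diagonal},\qquad \mathcal C_z\in D^{\ge\gamma-n-f_2-1}\ \text{ on it}.\tag{3.3}$$

*Upper bound.* We first claim that $Q_1$ is MCM over the stable locus of $\mathcal X$. Let $x$ be stable and $y$ polystable. On a Luna slice of $\mathcal X\times\mathcal Y$ at $(x,y)$, the minimal resolution of $P\otimes F_1$ has length $\dim B$. By Proposition 3.3 its terms have $\nu$-weights in the *open* interval $(-\eta_\nu,\eta_\nu)$. By Van den Bergh's criterion their invariants are MCM. So $Q_1$, whose support has codimension $\dim B$, has an MCM resolution of length $\dim B$. This proves the claim.

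Let $\mathbb DQ_1$ be the dual of $Q_1$ relative to $\mathcal X$. Near $y_1$ it lies in degrees $[-n,-n+f_1]$. By the claim, its cohomology in degrees $>-n$ is supported over the strictly semistable locus of $\mathcal X$. By (H1), direct image from that locus to $B$ has cohomological dimension $<n$. Now $K=Rp_{13*}(\mathbb DQ_1\otimes_{\mathcal O_{\mathcal X}}Q_2)$, and $Q_2$ is flat over $\mathcal X$. Hence
$$\mathcal C_z\in D^{\le\max(0,\,f_1-1)}.\tag{3.4}$$

*Conclusion.* Suppose that $z$ is off the diagonal. Then (3.2)–(3.4) force $f_1=\epsilon(b)=0$. So $b$ is elliptic, $f_2=0$ and $\gamma=n$. By Lemma 2.2 both $y_i$ are regular, say $y_2=\tau y_1$. Since $K_z\ne0$, we have $R\Gamma(\mathcal X_b,P_\tau)\ne0$. Lemma 3.1 gives $\tau=0$, a contradiction.

Suppose that $z=(y,y)$. If $f(y)>0$ then $\epsilon(b)\ge1$, and (3.2)–(3.4) are incompatible. If $f(y)=0$, they give $\operatorname{codim}y\le1$. So $y$ is a regular point over $B^1$, and we may take $F_1=F_2$ to be a line bundle.

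Mukai's theorem excludes codimension zero. In codimension one, the bounds above show that $K_z$ is a torsion-free module of rank one over the discrete valuation ring $\mathcal O_{Y,y}$. The unit map into it is nonzero at $y$, because $P_y\ne0$. So the unit map is an isomorphism, and again $\mathcal C_z=0$. ∎

### 3.4 Flatness

**Theorem 3.5.** *Condition* (F) *holds over all of $B$.*

With Proposition 3.2 and Theorem 3.4, this proves Theorem A. We prove that $P$ is flat over $\mathcal X$. The only properties of $P$ used are generic duality, (2.2) and (2.3), so the other three cases are the same.

**Codimension one.** Work over the strict henselisation of $B$ at a point of codimension one. Each component of $\mathcal P$ and of ${}^L\mathcal P$ has a section there. Twisting by the corresponding line bundles removes the central weights, so we may replace $\mathcal X,\mathcal Y$ by the regular schemes $X,Y$.

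The direct image of $P\otimes\theta_Y^k$ on $X$ is reflexive. Its nonfree locus has codimension $\ge3$, and is $A$-stable by (2.3). Every orbit has dimension $\ge n-1$, so this locus is empty. As this holds for all large $k$, the sheaf $P$ is flat.

After shrinking $B^1$, condition (F) thus holds over $B^1$. There $\Phi$ is an equivalence, and its inverse has kernel $P^{-1}[n]$.

**Test objects.** Put $G_D=\prod_{x\in D}G$. Let it have Cartan subalgebra $\mathfrak t_D$, Weyl group $W_D$ and character lattice $\Lambda$. Taking residues maps $B$ onto $\mathfrak t_D/W_D$. Put
$$\tilde B=B\times_{\mathfrak t_D/W_D}\mathfrak t_D,\qquad\tilde{\mathcal X}=\mathcal X\times_B\tilde B .$$
Over $B^1$ the residue determines a Borel reduction on $\tilde{\mathcal X}$. This gives line bundles $\mathcal O(\mu)$ for $\mu\in\Lambda$, which are translation invariant on the fibres. Likewise we have line bundles $\mathcal O(\lambda)$ on $\tilde{\mathcal Y}$, for $\lambda\in{}^L\Lambda$.

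Fix a component $\mathcal Y^w$ and a weight $\lambda$. Over $B^1$, the transform $\Phi(\theta_Y^k\otimes\mathcal O(\lambda))$ is a vector bundle on one component $\tilde{\mathcal X}^\chi$, for large $k$. Let $V_{k,\lambda}$ be its reflexive extension, regarded as an $\mathcal O_{\mathcal X}$-module.

**Proposition 3.6.** *For all large $k$, the sheaf $V_{k,\lambda}$ is locally free at every point over $0\in B$.*

*Proof.* Choose $\omega\in\Lambda$ with central character $w$. Over $B^1$ consider
$$\Psi=\Phi\circ\bigl(\theta_Y^k\otimes\mathcal O(\lambda)\otimes-\bigr)\circ\Phi^{-1}[-n],\qquad E_j=\Psi(\theta^j\otimes\mathcal O(\omega)),$$
where the argument of $\Psi$ is taken on the neutral component. For large $k$, the kernel of $\Psi$ twisted by $\mathcal O(\omega)$ is a reflexive sheaf, flat over the target. Extend it to a reflexive sheaf $\mathcal K$ on $\tilde{\mathcal X}^\chi\times_BX^0$. For large $j$, the object $E_j$ is a vector bundle with reflexive extension $\mathrm{pr}_*(\mathcal K\otimes\theta^j)$.

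On $\tilde{\mathcal X}\times_B\mathcal P^\circ$, the sheaf $\mathcal K$ is the pullback of $V_{k,\lambda}$ under $(x,\sigma)\mapsto\sigma^{-1}x$, up to a line bundle. Pull back further along the étale isogeny $k\psi$. By (2.2) and (2.3) we obtain the pullback of $V_{k,\lambda}$ under the projection, again up to a line bundle. So it suffices to show that $\mathcal K$ is flat over $\mathcal X$ at each point $x$ over $0$.

*The action of $W_D$.* For $\mu$ in the root lattice of ${}^LG_D$, the bundle $\mathcal O(\mu)$ defines a rational section $a_\mu$ of $A$ over $\tilde B$. By Lemma 2.1(c), the Picard group of $\tilde{\mathcal X}^\chi$ over $B^1$ is $\operatorname{Pic}\mathrm{Bun}_G^\chi\oplus\Lambda$. Hence $P_{\phi a_\mu}=\mathcal O(\kappa\mu)$ modulo torsion, for a $W_D$-equivariant linear map $\kappa$.

Replace $\theta$ by a power, so that $\kappa({}^L\Lambda)$ lies in the root lattice and $|Z|$ divides $m$. Put
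$$p=mkj-1,\qquad\nu=-j\kappa\lambda-\omega .$$
Let $\varrho$ be the constant of Proposition C.1. Take $k$ large enough that $\|\nu\|<\varrho p$ for all large $j$.

*Reduction modulo $p$.* Suppose that $\mathcal T=\mathcal Tor_1^{\mathcal O_{\mathcal X}}(\mathcal K,\mathbb C_x)$ is nonzero. Spread out all our data over a finitely generated subring of $\mathbb C$. After localising that ring, the following hold on every geometric fibre:

* the geometric properties in Section 2 that are used in the appendices, and the equivalence over $B^1$;
* reflexivity of $\mathcal K$;
* compatibility of the Tor sheaves at $x$ with specialisation, and $\mathcal T\ne0$.

By relative Serre vanishing, for all $j\ge j_0$ and on every fibre,
$$\operatorname{Tor}_1\bigl(\mathrm{pr}_*(\mathcal K\otimes\theta^j),k(x)\bigr)=H^0(\mathcal T\otimes\theta^j)\ne0 .\tag{3.5}$$
By Dirichlet's theorem we may take $j$ arbitrarily large with $p$ prime. Specialise to characteristic $p$.

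By Lemma B.3, $E_j$ has homogeneous endomorphism sheaf on every fibre over $B^1$. Generically it is simple and semihomogeneous, of rank $p^n$ and slope $-j\theta/p$. For $v\in W_D$, the bundle $v^*E_j$ arises from $E_j$ by translating by $a_{v\lambda-\lambda}$ and replacing $\omega$ by $v\omega$. In the notation of Appendix B, formula (B.1) gives
$$v^*E_j-E_j=\mathcal O(v\nu-\nu)$$
modulo torsion of order prime to $p$.

Let $S$ be the henselisation of $B$ at $0$, and put $\tilde S=S\times_B\tilde B$. Proposition C.1 provides an MCM sheaf $\mathcal E_\nu$ over $\tilde S$ with all these properties. It has the same central weight as $E_j$, because $p\equiv-1$ modulo $|Z|$.

Thus $E_j-\mathcal E_\nu$ is $W_D$-invariant modulo torsion prime to $p$. By Lemma C.2 we can make this difference zero, by translating $\mathcal E_\nu$ by a section of $\mathcal P^\circ$ and tensoring it with a line bundle. Neither operation affects the MCM property.

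The two sheaves are now isomorphic on the generic fibre. Since $\tilde S$ is factorial, Lemma B.2 lets us rescale the isomorphism so that it extends over every point of codimension one. Both sheaves are reflexive, so $\mathrm{pr}_*(\mathcal K\otimes\theta^j)$ is MCM over $S$. It is then locally free on the smooth stack $\mathcal X$, contradicting (3.5). ∎

To pass from these test objects to representations, let $q$ be the Grothendieck–Springer map of ${}^L\mathfrak g_D$. For dominant $\lambda$, the complex $A_\lambda=Rq_*\mathcal O(\lambda)$ is a sheaf, and it is reflexive because $q$ is small. Its derived dual is $Rq_*\mathcal O(-\lambda)$.

**Lemma 3.7.** *For each irreducible representation $U$ of ${}^LG_D$, the bundle $U\otimes\mathcal O$ on ${}^L\mathfrak g_D$ is a summand of an equivariant vector bundle $M$ that has a finite filtration by sheaves $A_\mu$.*

*Proof.* Write $U$ as the space of sections of $\mathcal O(\lambda)$ on the flag variety. We use the Bott–Samelson object attached to $\lambda$ in [MR, §§5.3–5.4], which has both a costandard and a standard filtration. Thus it is an iterated extension of objects $\beta\cdot\mathcal O(\mu)$, with last quotient $\mathcal O(\lambda)$. It is also an iterated extension of objects $\beta\cdot\mathcal O(-\mu)$. Here $\mu$ is dominant and $\beta$ lies in the finite braid group, whose action does not change $Rq_*$.

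Its direct image $M$ is therefore filtered by sheaves $A_\mu$, and so is the derived dual of $M$. Hence $M$ is locally free. Being graded, it has the form $U'\otimes\mathcal O$. It surjects onto $A_\lambda$, whose lowest graded piece is $U$. So $U$ is a summand of $U'$. ∎

*Proof of Theorem 3.5.* Pull $M$ and its filtration back to $\mathcal Y$ by the residue map, which is smooth on the stable locus.

There is an open set $B^2$ of elliptic points, with complement of codimension $\ge3$, over which the finitely many $A_\mu$ are flat. Indeed, a reflexive sheaf is flat over points of $B$ of codimension $\le2$. The Levi loci have codimension $\ge\ell$. Vanishing of the discriminant at three points of $C$ imposes three independent conditions.

Let $\mathcal X^\circ$ be the union of $\mathcal X|_{B^1}$ and the regular locus over $B^2$. Its complement has codimension $\ge3$. Over the first piece the $A_\mu$ are locally free and $P$ is flat. Over the second piece $P$ is a line bundle. So for large $k$, the reflexive sheaf $\mathrm{pr}_*(P\otimes M\otimes\theta_Y^k)$ is filtered on $\mathcal X^\circ$ by the sheaves $V_{k,\mu}$.

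Extensions of vector bundles extend across codimension three. By Proposition 3.6, this direct image is therefore locally free at the points over $0$, for all large $k$. So $\pi_*(P\otimes U)$ is flat over $\mathcal X$ at those points, for every $U$.

By (H4), the space of framings along $D$ of the points of $\mathcal Y$ is an algebraic space, and hence it is affine over $Y$. The pullback of $P$ to it has direct image $\bigoplus_UU^*\otimes\pi_*(P\otimes U)$. Thus $P$ is flat at all points over $0$. The image in $B$ of the nonflat locus is closed and conical, so it is empty. ∎

## 4. Examples of dual categories

**Example 4.1.** For $G=Sp(2r)$ the stack $\mathcal X$ is connected and has two central weights. Theorem A identifies its two quasi-BPS categories with those of the two components of the stack for $SO(2r+1)$. All of these stacks have strictly semistable points.

**Example 4.2.** Let $G$ be simply connected, and let $\mathcal H_{\mathfrak g}$ be the rigidification of $\mathcal X$ by $Z$. For every subgroup $\Gamma\subset H^1(C;Z)$,
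$$\mathbb T(\mathcal H_{\mathfrak g}/\Gamma)\simeq\mathbb T(\mathcal H_{{}^L\mathfrak g}/\operatorname{ann}\Gamma).$$
To see this, apply Theorem A with $\chi=w=0$. By (2.2), $\Phi$ intertwines tensoring by $P_\gamma$ with translation by $\gamma\in\Gamma$. The $P_\gamma$ are the torsion line bundles given by the cup product pairing [CZ, §3]. So $\bigoplus_{\gamma\in\Gamma}P_\gamma$ defines the cover $\mathcal H_{{}^L\mathfrak g}/\operatorname{ann}\Gamma\to\mathcal Y^0$. Now pass to $\Gamma$-equivariant objects.

If $\mathfrak g$ is simply laced and $\Gamma$ is Lagrangian, we obtain a self-duality over the whole base. This is the logarithmic version of the self-duality of [De] on the neutral component.

**Example 4.3.** Take $D=x+x'$, and let $f\in\mathcal O(B)$ be the difference of the Killing squares of the two residues. Let $\alpha$ be a differential with residues $1$ and $-1$ at $x$ and $x'$. By Serre duality, the critical points of $f$ on $\mathcal X$ are the pairs $(E,\varphi_0+\xi\alpha)$, where $\varphi_0$ is a holomorphic Higgs field and $\xi\in H^0(\operatorname{ad}E)$ commutes with it. These are points of the $(-1)$-shifted cotangent stack of the stack of $K_C$-valued Higgs bundles.

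Since $\Phi$ is $B$-linear, it identifies the two-periodic categories of matrix factorisations of $f$ in $\mathbb T(\mathcal X)$ and in $\mathbb T(\mathcal Y)$. This route to the canonical twist follows [PT1].

## Appendix A. Dimension estimates

*Proof of Lemma 2.1(a).* This refines the $\delta$-regularity of [Ng, CFFM]. The fibres of $B\to\mathfrak t_D/W_D$ have dimension $n$. We claim that an irreducible subvariety of such a fibre, with generic invariant $\delta$, has dimension at most $n-\delta$.

Generically on the subvariety, the normalisations $\Sigma_b$ of the reduced cameral curves form a smooth family. It carries a tautological $\mathfrak t$-valued logarithmic form $\vartheta$ with constant residues. So $d\vartheta$ is holomorphic. Contracting with it embeds the tangent space of the subvariety in $H^0(\Sigma_b,\mathfrak t\otimes K_{\Sigma_b})^W$. By (H2), this space has the dimension of the abelian quotient of $A_b$. The claim follows.

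Hence $\epsilon(b)$ is at least the codimension of the image of $b$ in $\mathfrak t_D/W_D$. If $b$ comes from a proper Levi subgroup, the residue theorem imposes one condition on that image. If $\tilde C_b$ is not reduced, the discriminant vanishes at each of the $\deg D\ge2$ poles.

*(b).* It suffices to show that the stack of pairs $(x,\xi)$, with $x\in\mathcal X_b$ and $0\ne\xi\in\operatorname{Lie}\operatorname{Aut}(x)$, has dimension $\le n-2$. By (H4), such a pair is a Higgs bundle for the centraliser $G_\xi$, whose associated bundles are semistable of degree zero.

Let $R$ be the reductive quotient of $G_\xi$, and let $\mathfrak u$ be its nilradical. The lifts of a given $R$-Higgs bundle are unobstructed and form a stack of dimension $\ell\dim\mathfrak u$. The $R$-Higgs bundles that occur lie in finitely many Hitchin fibres. These have dimension at most $\ell\dim\mathfrak n_R+(g-1)\operatorname{rk}R$. (The usual proof of this bound stratifies the nilpotent cone by Jacobson–Morozov parabolics, and does not need $R$ to be connected.)

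Let $M$ be the centraliser of the semisimple part of $\xi$, and put $z=\dim Z(M)$. The conjugacy class of $\xi$ depends on $z$ parameters, and $\dim\mathfrak u+\dim\mathfrak n_R\le\dim\mathfrak n_M\le\dim\mathfrak n-z$. So the pairs have dimension at most
$$n-z(\ell-1)-(g-1)(r-\operatorname{rk}R).$$
Either $z>0$, or $\xi$ is nilpotent and $\operatorname{rk}R<r$. In both cases this is at most $n-2$.

*(c).* Consider the Harder–Narasimhan stratum of $\mathrm{Bun}_G$ whose parabolic has nilradical $\mathfrak u$. Its codimension is $\deg\mathfrak u_E+(g-1)\dim\mathfrak u$. Over it, the space of Higgs fields exceeds the expected dimension by $h^0(\mathfrak u_E(-D))\le\deg\mathfrak u_E$. So its preimage has codimension $\ge g-1\ge2$. Strictly semistable bundles have codimension $\ge g-1$, and there is no excess over them.

*(d).* A general point $b$ of a component of the discriminant has one nontransverse point, and this point is not in $D$. There $b$ is either simply tangent to the discriminant divisor, or crosses a rank two stratum in a general direction. In the second case the cameral curve is locally $x^h+y^h=cxy$ with $c$ general. So in both cases it is nodal, and $A_b$ is semiabelian. By (a), $\delta\le1$.

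Fix the 1-jet of $b$ at the nontransverse point. Bertini's theorem, applied to the very ample bundles $L^{d}(-2c_0)$ for $d\ge2$ and $c_0$ that point, shows that $\tilde C_b$ is irreducible. It has simple branch points for every root length. So $\pi_0(\mathcal P_b)=\pi_1(G)$ by [Ng, §4.10], and the fibres are integral by (H3).

Automorphisms lie in $T^W$ [Ng, §4.11]. The Higgs field is regular wherever the discriminant vanishes to order $\le1$. This applies along $D$. It also applies at the simple branch points, where it forces every root to be trivial on an automorphism. ∎

## Appendix B. Bundles on degenerate fibres

We work on geometric fibres over $B^1$, in characteristic zero or after specialisation. Central weights are removed by twisting. Write $X_b$ and $Y_b$ for single components of the fibres. They are integral, and the $P_{-,y}$ form a flat family of MCM sheaves of rank one.

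Call a sheaf $F$ on $X_b$ *homogeneous* if $\Phi^{-1}F$ has finite support. Equivalently, $F$ is an iterated extension of sheaves $P_{-,y}$.

**Lemma B.1.** *Suppose that $t_\sigma^*F\cong F$ for all $\sigma\in A_b$, and that $R\Gamma(F\otimes P_\tau)=0$ for all but finitely many $\tau\in{}^LA_b$. Then $F$ is homogeneous. In characteristic $p$, this applies to the Frobenius direct image of $\mathcal O_{X_b}$.*

*Proof.* The support of $\Phi^{-1}F$ meets ${}^LA_b$ in a finite set. Since $\delta\le1$, the rest of $Y_b$ is a finite union of orbits $O$, each a torsor under an abelian variety. The complex $\Phi^{-1}F$ is invariant under tensoring with every $P_\sigma$. Suppose that its support contains a curve in $O$. Taking determinants, the $P_\sigma$ are torsion of bounded order on the normalisation of this curve. This is impossible, because $A_b\to\operatorname{Pic}^0(O)$ is onto by (2.3).

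For the last assertion, the twisted cohomology is $R\Gamma(P_{p\tau})$, which vanishes unless $p\tau=0$. ∎

**Lemma B.2.** *Let $E$ be a vector bundle on $X_b$. If $\mathcal End(E)$ is homogeneous and $\gcd(\operatorname{rk}E,\chi(E))=1$, then $E$ is slope stable. Consequently, if two bundles over a discrete valuation ring have special fibres of this kind, then any isomorphism of their generic fibres extends after rescaling.*

*Proof.* Homogeneous sheaves are MCM and semistable of slope zero. We claim that a saturated subsheaf $I$ of slope zero in a homogeneous sheaf $F$ is homogeneous. Pick $P_{-,y}\subset F$ with homogeneous quotient. If $I$ meets it, then $I$ contains it. Otherwise $I$ embeds in the quotient and agrees with its saturation there in codimension one. Since $I$ satisfies $S_2$, it is saturated. In both cases the claim follows by induction.

Let $N\subset E$ be saturated, of slope at least that of $E$. Then $N\otimes E^*\subset\mathcal End(E)$ has slope zero, so it is homogeneous. Therefore
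$$\chi(N\otimes E^*\otimes H)=\operatorname{rk}N\cdot\operatorname{rk}E\cdot\chi(H)$$
for every vector bundle $H$. The same holds with $E$ in place of $N$. The class of $E^*$ is invertible in $K^0(X_b)_{\mathbb Q}$, so $\chi(N)/\operatorname{rk}N=\chi(E)/\operatorname{rk}E$. Coprimality gives $N=E$.

For the last assertion, rescale the isomorphism so that it is nonzero on the special fibre, and use stability. ∎

We recall some results of Mukai [Mu, §§5–7] on smooth fibres. A simple bundle with homogeneous endomorphism sheaf is semihomogeneous. If $p\nmid j\chi(\theta)$, then the simple semihomogeneous bundles of slope $-j\theta/p$ have rank $p^n$. They form a single orbit under tensoring by $\operatorname{Pic}^0$, with stabiliser the group scheme $\operatorname{Pic}^0[p]$.

So two such bundles $E,E'$ over a field have a rational *difference*
$$E'-E:=p\tau,\qquad\text{where }E'\cong E\otimes P_\tau\text{ geometrically}.$$
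It vanishes exactly when $E\cong E'$. It depends only on the bundle $\mathcal Hom(E,E')$, through the support of its transform. Moreover $\det\mathcal Hom(E,E')=p^{2n-1}(E'-E)$ and $t_\sigma^*E-E=-j\phi\sigma$.

**Lemma B.3.** *In the situation of Proposition 3.6, with $p$ a large prime, $\mathcal End(E_j)$ is homogeneous on every fibre over $B^1$. On smooth fibres $E_j$ is simple and semihomogeneous, of slope $-j\theta/p$ and rank $p^n$. Its Euler characteristic is prime to $p$.*

*Proof.* Put $H=\theta^j\otimes\mathcal O(\omega)$. By (2.2) and (2.3), $\Psi$ commutes with translations, and $P_\tau\otimes\Psi H\cong\Psi(P_\tau\otimes t_{-k\psi\tau}^*H)$. Thus
$$P_\tau\otimes E_j\cong\Psi(H\otimes P_{-p\tau}),\qquad t_\sigma^*E_j\cong\Psi(H\otimes P_{j\phi\sigma}).\tag{B.1}$$
Hence $t_{p\sigma}^*E_j\cong E_j\otimes P_{-j\phi\sigma}$. Since $\Psi$ is an equivalence, $R\operatorname{Hom}(E_j,E_j\otimes P_\tau)=R\Gamma(P_{-p\tau})$. Now apply Lemma B.1 and Mukai's results. The Euler characteristic is $(-j)^n\chi(\theta)$. ∎

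## Appendix C. Quantisation in characteristic $p$

All data are now specialised to an algebraically closed field of large characteristic $p$. Fix a component $\mathcal X^\chi$. Let $S$ be the henselisation of $B$ at $0$, and put $\tilde S=S\times_B\tilde B$. Their function fields are $F$ and $\tilde F$. Fix an invariant norm on $\Lambda$, and let $2\varrho$ be the least length of a nonzero element.

**Proposition C.1.** *Let $p\nmid j$ and $\|\nu\|<\varrho p$. There is an MCM sheaf $\mathcal E_\nu$ on $\mathcal X^\chi\times_B\tilde S$, of central weight $p^{-1}\nu|_Z$, with the following properties.*

1. *Over each point of codimension $\le1$, it is a vector bundle with homogeneous endomorphism sheaf.*
2. *Its generic fibre is simple and semihomogeneous, of slope $-j\theta/p$.*
3. *For $v\in W_D$, we have $v^*\mathcal E_\nu-\mathcal E_\nu=\mathcal O(v\nu-\nu)$.*

*Proof.* **Step 1: differential operators.** Let $N\to\mathcal X^\chi$ be the $G_D$-torsor of framings along $D$. It is a smooth algebraic space. It is open in the cotangent bundle of the stack of framed bundles, with the residue as moment map.

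Crystalline differential operators twisted by $\theta^c$ form an equivariant Azumaya algebra $\mathcal D$ on the Frobenius twist of $N$ [BMR, BB, BFG]. It receives a homomorphism from $U=U\mathfrak g_D$ that is compatible with $p$-centres. We start from the inverse Frobenius twist of $(C,D)$, so that $\mathcal D$ lives on our $N$.

Let $G_1$ and $B_1$ be the Frobenius kernels of $G_D$ and of its Borel subgroup. For a representation $V$ and $\mu\in\Lambda$, put
$$\mathcal A(V)=(\mathcal D\otimes V)^{G_1},\qquad\tilde{\mathcal A}(\mu)=(\mathcal D/\mathcal D\mathfrak n_D\otimes\mu)^{B_1},\qquad\tilde{\mathcal A}=\tilde{\mathcal A}(0).$$
The Harish-Chandra centre $\mathfrak Z=\mathcal O(\mathfrak t_D)^{W_D}$, normalised with the $\rho$-shift, acts on $\mathcal A(V)$ on both sides.

Let $\mathbf B$ be the space of triples $(b,t,\hbar)\in\tilde B\times\mathfrak t_D\times\mathbb A^1$ such that $t^p-\hbar^{p-1}t$ is the residue of $b$. It is an affine space with a contracting $\mathbb G_m$-action.

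Over $B^1$ the group $G_D/Z$ acts freely on $N$. So quantum Hamiltonian reduction [BFG, §4] and the Rees construction give the following there.

* $\tilde{\mathcal A}(\mu)$ is the fibre at $\hbar=1$ of a $\mathbb G_m$-equivariant vector bundle on $\mathcal X\times_B\mathbf B$. The fibre at $\hbar=0$ is the direct image of $\mathcal O(\mu)$ under the Frobenius of $\tilde{\mathcal X}$ relative to $\mathfrak t_D$.
* $\tilde{\mathcal A}$ is Azumaya of rank $p^{2n}$, and $\tilde{\mathcal A}(\mu)$ is a Morita bimodule between its values at $t$ and $t+\mu$.

There is a natural map
$$\mathcal A(V)\otimes_{\mathfrak Z}\mathcal O(\mathfrak t_D)\to(\mathcal D/\mathcal D\mathfrak n_D\otimes V)^{B_1}.\tag{C.1}$$
Its target is filtered by the $\tilde{\mathcal A}(\mu)$, for $\mu$ running over the weights of $V$. It is an isomorphism at $\hbar=0$, because the residues are regular.

**Step 2: from $\hbar=0$ to $\hbar=1$.** Consider a closed conical subset of $\mathbf B|_{B^1}$ that misses $\hbar=0$. Each component of its closure contains the origin, and meets $\{\hbar=0\}$ only over $B\setminus B^1$. So the subset has codimension $\ge2$.

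At $\hbar=0$, each fibre of $\tilde{\mathcal A}$ is filtered by Frobenius direct images of $\mathcal O_{X_b}$. It is therefore homogeneous, by Lemma B.1. Homogeneity is an open condition. We conclude that at $\hbar=1$, over all points of codimension $\le1$, the algebra $\tilde{\mathcal A}$ is homogeneous and (C.1) is an isomorphism.

By Lemma 2.1(c), the stack $\mathcal X^\chi\times_B\mathbf B$ is, up to codimension two, an affine space bundle over the product of $\mathbb A^1$ with the stack of stable bundles with flags along $D$. Its Picard group is therefore $\operatorname{Pic}\mathrm{Bun}_G^\chi\oplus\Lambda$. The same holds for each slice with $\hbar$ constant, and for the generic fibre of such a slice. This group has no $p$-torsion. Computing at $\hbar=0$, we find
$$\det\tilde{\mathcal A}(\mu)=\det\tilde{\mathcal A}\otimes\mathcal O(\mu)^{p^{2n-1}}.\tag{C.2}$$
The same formula holds for the bimodule that changes $c$, with a power of $\theta$ in place of $\mathcal O(\mu)$.

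**Step 3: an Azumaya algebra on the whole stack.** Over $S$, the centre $\mathfrak Z$ splits into blocks indexed by $(\Lambda/p)/W_D$. Let $e$ be the idempotent of the block of $0$, the Steinberg block. The algebra $Ue$ is Azumaya over its $p$-centre [BMR, §5.2]. So
$$e\mathcal De=Ue\otimes\mathcal C,\qquad\mathcal C=(e\mathcal De)^{G_1},$$
and $\mathcal C$ is an Azumaya algebra on all of $\mathcal X^\chi_S$. Moreover
$$\mathcal A(V)e=\mathcal Hom_{Ue\text{-}Ue}\bigl(Ue,\,e(\mathcal De\otimes V)\bigr)$$
is locally free, because $Ue$ is a separable algebra.

Let $s_\mu:\tilde S\to\mathbf B|_{\hbar=1}$ be the section through $t=\mu$. By (C.1), the pullback of $\mathcal C$ to $\tilde S$ is $s_0^*\tilde{\mathcal A}$ in codimension one.

**Step 4: $\mathcal C$ splits.** Let $\alpha$ be its Brauer class on the generic fibre $X_F$. The order of $\alpha$ is a power of $p$.

Over $\bar F$, the framed Higgs bundles in this fibre with a fixed residue form a torus bundle $\tilde A\to X_{\bar F}$. It is a torsor under a semiabelian variety. On it the algebra $Ue$ is constant. So $\alpha$ pulls back to the class of $\mathcal D$, which is the class attached to the Liouville form [OV, §4]. That form restricts to a translation-invariant form on $\tilde A$. The $p$-curvature map is surjective on invariant forms, so the class vanishes. As $\tilde A\to X_{\bar F}$ has a rational section, $\alpha$ vanishes over $\bar F$.

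The Picard scheme is smooth, so $\alpha$ defines a class in $H^1(F,\operatorname{Pic})$. Galois acts on the Néron–Severi group through a finite group, of order prime to $p$ once $p>4n^2+1$. After multiplying by an integer prime to $p$, the class therefore comes from $H^1(F,\operatorname{Pic}^0)$.

Pull $\alpha$ back along the maps $a_\lambda:\tilde C_F\to X_F$, for a finite spanning set of cocharacters $\lambda$ of class $\chi$. These maps extend over the codimension one points of the regular scheme $\tilde C_S$, which lie over $B^1$. By purity [Če], $a_\lambda^*\alpha$ lies in $\operatorname{Br}(\tilde C_S)$. This group is zero, since $\tilde C_S$ is a projective curve over a strictly henselian ring [COP, §1].

The map $\operatorname{Pic}^0(X_F)\to\prod_\lambda\operatorname{Jac}(\tilde C_F)$ has a left inverse up to an integer independent of $p$. The curve $\tilde C_F$ has a divisor of degree $|W|$. So the class in $H^1$ vanishes, and $\alpha$ comes from $\operatorname{Br}F$. The same divisor then shows that $\alpha=0$.

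A reflexive extension of a splitting module is locally free on the regular stack $\mathcal X^\chi_S$. Thus $\mathcal C=\mathcal End(\mathcal E_0)$, where $\mathcal E_0$ has rank $p^n$ and central weight zero.

**Step 5: the slope.** On the geometric generic fibre, $\mathcal End(\mathcal E_0)$ is homogeneous. After an isogeny and a twist, $\mathcal E_0$ is therefore numerically flat. So numerically $\operatorname{ch}\mathcal E_0=p^ne^{\mu_0}$, where $\mu_0$ is its slope.

The cover of $B$ that trivialises the Néron–Severi group is $\mathbb G_m$-equivariant. Its normalisation is then a cone, with one point over $0$. So a class invariant under the Galois group of $F$ is invariant under that of the function field of $B$. Since $\operatorname{Pic}\mathcal X^\chi$ has rank one, $\mu_0=r_0\theta$ with $r_0\in\mathbb Q$.

The Euler characteristic $p^nr_0^n\chi(\theta)$ is an integer, so $pr_0$ is $p$-integral. By (C.2), changing $c$ by one changes $r_0$ by $1/p$. Twisting by $\det\mathcal E_0$ changes it by $p^nr_0$. These two numbers generate a subgroup of $\mathbb Q$ containing $r_0$. So we may arrange that $r_0=-j/p$. Then $\mathcal E_0$ is generically stable by Lemma B.2, hence simple and semihomogeneous.

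**Step 6: the sheaf $\mathcal E_\nu$.** Let $V$ be the Weyl module with extremal weight $\nu$. Consider the vector bundle $\mathcal A(V)e\otimes_{\mathcal C}\mathcal E_0$ on $\mathcal X_S^\chi$, with its left action of $\mathfrak Z$. Let $\mathcal F$ be its summand in the block $\mathfrak Z_\nu$ of $\nu$. Put
$$\mathcal E_\nu=\mathcal F\otimes_{\mathfrak Z_\nu}\mathcal O(\tilde S),$$
where $\mathfrak Z_\nu\to\mathcal O(\tilde S)$ is given by $s_\nu$. This ring extension is finite and free, so $\mathcal E_\nu$ is MCM. It has the stated central weight.

Since $\|\nu\|<\varrho p$, the weights of $V$ are distinct modulo $p$. By (C.1), we have $\mathcal E_\nu=s_0^*\tilde{\mathcal A}(\nu)\otimes_{\mathcal C}\mathcal E_0$ generically. So $\mathcal E_\nu$ has rank $p^n$ and slope $-j\theta/p$. In codimension one it is a module over the Azumaya algebra $s_\nu^*\tilde{\mathcal A}$, which is therefore its endomorphism sheaf. This proves (1), and (2) follows as in Step 5.

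Finally $v^*\mathcal E_\nu=\mathcal E_{v\nu}$, and generically $\mathcal Hom(\mathcal E_\nu,\mathcal E_{v\nu})=s_\nu^*\tilde{\mathcal A}(v\nu-\nu)$. So the difference of the two bundles is rational over the function field of $\mathbf B|_{\hbar=1}$. The Picard group there has no $p$-torsion, so (C.2) gives (3). ∎

**Lemma C.2.** *Let $d\in{}^LA(\tilde F)$ be $W_D$-invariant modulo torsion of order prime to $p$. Then $d=-j\phi s+p[M]$, for some $s\in\mathcal P^\circ(S)$ and some line bundle $M$ on $\mathcal X^\chi_S$.*

*Proof.* Below, a multiple means a multiple by an integer prime to $p$.

A multiple of $\psi d$ comes from an element $\sigma\in\mathcal P(F)$. The $T$-torsor $\iota\sigma$ extends to the regular scheme $\tilde C_S$, and its norm extends $|W|\sigma$ over $S$. A further multiple lies in $\mathcal P^\circ(S)$, because $\pi_0(\mathcal P_0)=H^1(C;Z)$. By Hensel's lemma, $A(S)$ is divisible by every integer prime to $p$. So we can choose $s$ such that $d'=d+j\phi s$ is torsion of order prime to $p$.

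Such torsion points are unramified along the branch divisor of $\tilde S\to S$, whose inertia groups generate $W_D$. So $d'$ is defined over $F$. The obstruction to representing it by a line bundle is unramified in codimension one, hence lies in $\operatorname{Br}(S)=0$. This line bundle extends to the regular stack $\mathcal X_S^\chi$, and a suitable power of it is $M$. ∎
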